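# Trisection genus is not additive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that the trisection genus of closed oriented 4-manifolds is additive under connected sum. We show that every 4-manifold attains the Chu–Tillmann lower bound $\chi-2+3\operatorname{rk}\pi_1$ after connected sum with enough copies of $S^2\times S^2$. We then construct a manifold that does not attain it. The obstruction comes from contracting the loop of curve systems that a trisection defines on its central surface. As a consequence, the balanced trisection genus can strictly decrease under connected sum with $\mathbb{CP}^2$.

## 1. Introduction

Unless stated otherwise, 4-manifolds are smooth, closed, connected and oriented. A $(g;k_1,k_2,k_3)$-*trisection* is a decomposition $X=X_1\cup X_2\cup X_3$ in which $X_i\cong\natural^{k_i}S^1\times B^3$, the pairwise intersections are genus $g$ handlebodies, and the triple intersection is their common boundary $\Sigma$. Gay and Kirby [GK] proved that every $X$ has a trisection that is *balanced*, meaning $k_1=k_2=k_3$. The *trisection genus* $g(X)$ is the least genus of a trisection. We write $g_{\rm bal}(X)$ for the least genus of a balanced one.

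By Haken's theorem, Heegaard genus is additive under connected sum. The four-dimensional analogue is stated by Lambert-Cole and Meier.

**Additivity Conjecture** [LM, Conjecture 1.6]. *$g(X\#X')=g(X)+g(X')$ for all $X,X'$.*

It would imply the smooth four-dimensional Poincaré conjecture [LM, Proposition 1.7].

### Previous results

Chu and Tillmann [CT] showed that the *defect*
$$\delta(X)=g(X)-\bigl(\chi(X)-2+3\operatorname{rk}\pi_1X\bigr)$$
is non-negative, where rk is the least number of generators. The defect vanishes for the standard simply connected manifolds [ST], for many complex surfaces [LM], and for some manifold with each finitely presented fundamental group [Ar]. Additivity holds for summands of defect zero [AZ, Lemma 7.1]. The Chu–Tillmann bound is also the one used in the recent proof that $g$ is uncomputable [DKLR].

Trisections of genus at most two are standard [MZ], so an exotic copy of a manifold of genus at most two would contradict the conjecture. An exotic $S^2\times S^2$ was announced in the preprint [AP]. Apart from what would follow from such announcements, I know of no earlier counterexample, and of no closed orientable manifold shown to have positive defect. The present argument uses no exotic structures.

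### New results

**Theorem A.** *There is a 4-manifold $X$ with $\chi(X)=-4$ and $\operatorname{rk}\pi_1X=4$ such that every 4-manifold homotopy equivalent to $X$ has trisection genus at least $7$. In particular $\delta(X)\ge1$.*

**Theorem B.** *If $X$ is any 4-manifold with a $(g;k_1,k_2,k_3)$-trisection and $m\ge k_1+k_2+k_3$, then $\delta\bigl(X\#m(S^2\times S^2)\bigr)=0$.*

**Corollary C.** *The Additivity Conjecture is false, both for $g$ and for $g_{\rm bal}$. More precisely, there are 4-manifolds $Y_1,Y_2,Y_3$ with*

1. $g(Y_1\#(S^2\times S^2))\le g(Y_1)+1$, *although* $g(S^2\times S^2)=2$;
2. $g(Y_2\#\mathbb{CP}^2)\le g(Y_2)$;
3. $g_{\rm bal}(Y_3\#\mathbb{CP}^2)\le g_{\rm bal}(Y_3)-2$.

*Proof.* Take $X$ from Theorem A and add copies of $S^2\times S^2$ one at a time. By Theorem B the defect drops at some step. This gives (1).

For large $m$, the manifold
$$X\#(m+1)\mathbb{CP}^2\#m\overline{\mathbb{CP}}{}^2\cong X\#m(S^2\times S^2)\#\mathbb{CP}^2$$
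has defect zero. So the defect drops on adding one of these projective planes. Reversing orientation if necessary gives (2).

The defect defined using $g_{\rm bal}$ is a multiple of $3$, and it vanishes exactly when $\delta$ does; see (T1) below. It therefore drops by at least $3$ at some step of the same sequence. This gives (3). ∎

The examples have infinite fundamental group. I do not decide the simply connected case, or whether $\delta$ is unbounded.

### Method

The starting point is an idea of Islambouli [Is]. He regards each handlebody as the set of curve systems that define it on a common surface, and joins these sets by paths of curve systems. The intermediate systems need not define trisections, but they still control invariants of the 4-manifold, in his case the signature. Closed paths were later used by Kirby–Thompson [KT] and Islambouli–Klug [IK].

We use such paths to control the image of the fundamental class in $H_4(\pi_1X)$. A genus $6$ trisection of our $X$ would give a loop of multicurves. We contract this loop through multicurves whose complementary pieces have total genus at most two. We then show that such a contraction forces the fundamental class to vanish, which is a contradiction.

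Bounding genus by means of a family of surfaces was suggested by Hass–Thompson–Thurston [HTT]. Section 4 adapts Rolli's split quasimorphisms [Ro]. Section 5 is a parametrized form of Stallings' technique of pulling back points from the edges of a tree.

## 2. The stable genus

We use the following standard facts [GK, MSZ].

**(T1)** A trisection satisfies $\chi(X)=2+g-k_1-k_2-k_3$, and the maps $\pi_1\Sigma\to\pi_1X_i\to\pi_1X$ are onto. So it attains the Chu–Tillmann bound exactly when every $k_i$ equals $\operatorname{rk}\pi_1X$.

**(T2)** Parameters add under connected sum of trisections. The manifolds $\mathbb{CP}^2$ and $S^2\times S^2$ have $(1;0,0,0)$- and $(2;0,0,0)$-trisections. Summing with a genus one trisection of $S^4$ raises $g$ and one chosen $k_i$ by one. This adds to $\pi_1X_i$ a free generator that is trivial in $\pi_1X$.

**(T3)** The genus $g$ Heegaard splitting of $\partial X_i$ is the connected sum of the double of a genus $k_i$ handlebody with the standard genus $g-k_i$ splitting of $S^3$ [Wa].

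**(T4)** Call a link in a handlebody a *core link* if it consists of the cores of some of the summands in a boundary sum decomposition into solid tori. A $(g;k_1,k_2,k_3)$-trisection presents $X$ as the union of $X_1$, of $g-k_2$ two-handles, and of $\natural^{k_3}S^1\times B^3$. The two-handles are attached along a core link in one side of a genus $g$ Heegaard splitting of $\partial X_1$. Conversely, such a presentation gives a trisection with these parameters and first sector $X_1$ [GK, Lemmas 13 and 14; MSZ, §4].

The next lemma extends the passage from $S^4$ to $S^2\times S^2$ in [Is, §5].

**Lemma 2.1.** *Suppose $X$ has a $(g;k_1,k_2,k_3)$-trisection, and a member $y$ of a free basis of $\pi_1X_1$ is trivial in $\pi_1X$. Then $X\#(S^2\times S^2)$ has a $(g+1;k_1-1,k_2,k_3)$-trisection. Its first sector has fundamental group $\pi_1X_1/\langle\!\langle y\rangle\!\rangle$, with the induced map to $\pi_1X$.*

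*Proof.* Write $\partial X_1=V\cup V'$, with core link $L\subset V'$ as in (T4). Every free basis of the fundamental group of a handlebody is represented by a core link, since Nielsen moves are realized by handle slides. By (T3), the splitting therefore has a genus one summand $S^1\times S^2$ in which the core $c\subset V$ of the solid torus represents $y$.

The circle $c$ is null-homotopic in $X$. So surgery on it, with one of its two framings, gives $X\#(S^2\times S^2)$ [GS, §5.2]. Both framings are induced by framings in $\partial X_1$. The surgery can thus be performed by cutting $X$ along $\partial X_1$ and inserting a two-handle along $c$, followed by the same handle upside down.

The first handle cancels a one-handle of $X_1$, because $c$ meets a nonseparating sphere once and this sphere bounds a cocore [LP]. The result is $X_1'\cong\natural^{k_1-1}S^1\times B^3$. Its boundary is $V^*\cup V'$, where $V^*$ is the handlebody obtained from $V$ by surgery on $c$. The second handle is attached along the dual knot $c^*$, which is a core of $V^*$.

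Transfer from $V^*$ to $V'$ a neighbourhood of $c^*$ together with a radial arc joining it to $\partial V^*$. What remains of $V^*$ is the boundary sum of $(\text{punctured torus})\times I$ with a genus $g-1$ handlebody. We obtain a genus $g+1$ splitting of $\partial X_1'$ in which $L\cup c^*$ is a core link with $g+1-k_2$ components. Apply (T4). ∎

*Proof of Theorem B.* Let $r=\operatorname{rk}\pi_1X$. Use (T2) to add $r$ generators to $\pi_1X_1$. Multiplying the new generators by words in the old ones, arrange that they map to a generating set of $\pi_1X$. Multiplying the old generators by words in these, arrange that the $k_1$ old generators map to $1$.

Now apply Lemma 2.1 $k_1$ times. This gives a trisection of $X\#k_1(S^2\times S^2)$ with sector ranks $(r,k_2,k_3)$. Repeat for the other two sectors, and add any remaining copies of $S^2\times S^2$ by (T2). All three ranks are now $r$, so the defect is zero by (T1). ∎

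## 3. The example

Let $M$ be the result of $1/2$-surgery on the figure-eight knot. It is a hyperbolic integral homology sphere [Th, Chapter 4], and $\Gamma=\pi_1M$ has two generators $\gamma_1,\gamma_2$. The group $\Gamma$ is perfect and torsion-free. Each nontrivial abelian subgroup is infinite cyclic and has infinite cyclic commensurator.

Put
$$H=\Gamma\times\langle t\rangle=\pi_1(M\times S^1),\qquad x_1=\gamma_1t,\qquad x_2=\gamma_2 .$$
Both $x_i$ have infinite order. The commutator subgroup of $\langle x_1,x_2\rangle$ is $[\Gamma,\Gamma]=\Gamma$, so $x_1,x_2$ generate $H$. Every abelian subgroup of $H$ is isomorphic to $1$, $\mathbb Z$ or $\mathbb Z^2$.

Let $F$ be free on $u,v$. For $n\ge2$ set
$$w=(uv)(u^2v)\cdots(u^nv)\,u^{-n(n+1)/2}v^{-n}\in[F,F].$$
Take two copies $F_1,F_2$ of $F$ and form the amalgam
$$G=F_1*_{w=x_1}H*_{x_2=w}F_2 .$$
It is generated by $F_1$ and $F_2$. We have $H_1(G)=\mathbb Z^4$, and $H$ maps to zero in $H_1(G)$. Hence $\operatorname{rk}G=4$. By Mayer–Vietoris, $H_4(H)\to H_4(G)$ is an isomorphism.

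**Theorem 3.1.** *Let $n$ be sufficiently large. Suppose $Y$ has a trisection of genus at most $6$, and $\varphi:Y\to BG$ is onto on $H_1(-;\mathbb Q)$. Then $\varphi_*[Y]=0$ in $H_4(G;\mathbb Z)$.*

*Proof of Theorem A from Theorem 3.1.* The manifold $(M\times S^1)\#4(S^1\times S^3)$ has fundamental group $F_1*H*F_2$ and Euler characteristic $-8$. Let $X$ be obtained from it by surgery on two circles representing the amalgamation relations. Then $\pi_1X=G$ and $\chi(X)=-4$.

The trace of this construction is a bordism over $BG$ from $M\times S^1$ to $X$. Since $M\times S^1$ is aspherical, $[X]$ maps to a generator of $H_4(G)\cong\mathbb Z$. The same holds for any manifold homotopy equivalent to $X$. Apply Theorem 3.1 to its classifying map. ∎

The rest of the paper proves Theorem 3.1.

## 4. Almost multiplicative lifts to free products

For $J\subset[n]=\{1,\dots,n\}$, let $F^J$ be free on $u$, $v$ and letters $y_p$ for $p\in J$. Let $w_J$ be obtained from $w$ by replacing the syllable $u^p$ by $u^py_p$ for each $p\in J$. Using two copies of $F^J$, put
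$$Q_J=F_1^J*_{w_J=x_1}H*_{x_2=w_J}F_2^J .$$
Then $Q_\emptyset=G$. For $J'\subset J$, killing the extra letters gives a *projection* $Q_J\to Q_{J'}$ that is the identity on $H$.

If $J\neq\emptyset$, then $w_J$ contains some $y_p$ exactly once, so it belongs to a basis of $F^J$. Therefore

$$Q_J\text{ is the free product of }H\text{ and a free group whenever }J\ne\emptyset. \tag{4.1}$$

**Proposition 4.1.** *There are maps of sets $s_J:G\to Q_J$ with the following properties.*

1. *$s_\emptyset$ is the identity, $s_J(1)=1$, and the projections carry $s_J$ to $s_{J'}$.*
2. *For all $z,z'\in G$ there is a set $B(z,z')\subset[n]$ with at most $21$ elements such that $s_J(zz')=s_J(z)s_J(z')$ whenever $J\cap B(z,z')=\emptyset$.*

*Proof.* Say that an identity depending on $J$ holds *with $d$ exceptions* if it holds for all $J$ disjoint from some set of at most $d$ integers.

*Step 1: the free group.* Write $z\in F$ as an alternating product of nontrivial powers of $u$ and $v$, its syllables. Define $r_J(z)\in F^J$ by replacing each syllable $u^{\pm p}$ with $p\in J$ by $(u^py_p)^{\pm1}$. Then $r_J(z^{-1})=r_J(z)^{-1}$ and $r_J(w^i)=w_J^i$.

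In a product $zz'$, some whole syllables cancel, and then at most one pair of syllables merges. Hence $r_J(zz')=r_J(z)r_J(z')$ with $3$ exceptions. They are the absolute values of the exponents of the two merging syllables and of their product.

*Step 2: equivariance.* The word $w$ is cyclically reduced and has exactly one syllable equal to $u$, so it is not a proper power. Thus $C=\langle w\rangle$ is maximal cyclic and malnormal in $F$.

If $z\notin C$, then $CzC\ne Cz^{-1}C$. Indeed, $z^{-1}=w^izw^j$ would give $(zw^j)^2\in C$, and hence $z\in C$. So we can choose representatives $d$ for the double cosets other than $C$ that form a set closed under inversion. By malnormality, each $z\notin C$ is uniquely of the form $w^idw^j$. Define
$$s_J(w^idw^j)=w_J^i\,r_J(d)\,w_J^j,\qquad s_J(w^i)=w_J^i .$$
Identifying $C$ with $\langle w_J\rangle$, we have
$$s_J(1)=1,\quad s_J(z^{-1})=s_J(z)^{-1},\quad s_J(czc')=c\,s_J(z)\,c'\quad(c,c'\in C). \tag{4.2}$$
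By Step 1, $s_J(z)=r_J(z)$ with $6$ exceptions. Therefore $s_J(zz')=s_J(z)s_J(z')$ with $3\cdot6+3=21$ exceptions.

*Step 3: amalgams.* Suppose maps $s_J$ satisfying (4.2) are given on both factors of an amalgam over a subgroup $C$, with values in the corresponding factors of another amalgam over $C$. On a reduced product define
$$s_J(z_1\cdots z_l)=s_J(z_1)\cdots s_J(z_l).$$
Reduced expressions are unique up to moving elements of $C$ between adjacent terms. So this is well defined and satisfies (4.2).

Now multiply two reduced products. If the two middle terms lie in the same factor and have product $c\in C$, then their images under $s_J$ also have product $c$, by (4.2). Absorb $c$ into a neighbouring term and continue. When this process stops, at most one further multiplication inside a factor is needed to reach a reduced product. The process is independent of $J$. So the bound of $21$ exceptions passes from the factors to the amalgam.

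Apply this to $F_1*_{w=x_1}H$, using the identity map on $H$. If one of the two elements being multiplied lies in $H$, any final multiplication takes place in $H$, and there are no exceptions. So the resulting maps satisfy (4.2) for the subgroup $\langle x_2\rangle$. We may therefore apply the construction again to adjoin $F_2$. This proves (2), and (1) holds by construction. ∎

## 5. Multicurves over a free product

From now on $\Sigma$ is a closed oriented surface of genus $6$, and $\pi=\pi_1\Sigma$. A *multicurve* is a possibly empty set of distinct isotopy classes of essential simple closed curves with disjoint representatives. It has at most $15$ elements. Its *pieces* are the components of the surface cut along it. We identify a poset with its order complex.

For a homomorphism $\psi:\pi\to Q_J$, let $\mathcal C(\psi)$ be the poset, under inclusion, of multicurves $\sigma$ such that

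* every curve of $\sigma$ lies in $\ker\psi$, and
* for every piece $P$, the group $\psi(\pi_1P)$ is conjugate into $H$.

Call $\sigma$ *null* for $\psi$ if $\psi$ is trivial on every piece. Null multicurves belong to $\mathcal C(\psi)$.

If the union of two members of $\mathcal C(\psi)$ is a multicurve, it is again a member. Composing $\psi$ with a projection can only enlarge $\mathcal C(\psi)$.

**Lemma 5.1.** *If $J\ne\emptyset$, then $\mathcal C(\psi)$ is nonempty, connected and simply connected.*

*Proof.* By (4.1), $Q_J$ acts without inversions on a tree $T$, with trivial edge stabilizers and with vertex stabilizers conjugate to $H$. Give the edges length one and an invariant orientation. Let $\theta:T\to\mathbb R/\mathbb Z$ be the invariant map that restricts to the quotient map $[0,1]\to\mathbb R/\mathbb Z$ on each edge.

There are $\psi$-equivariant maps $\phi:\widetilde\Sigma\to T$, and any two are joined by the geodesic homotopy. Write $\bar\phi:\Sigma\to\mathbb R/\mathbb Z$ for the map induced by $\theta\phi$. Put $\eta=1/1000$.

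*Level sets give members of $\mathcal C(\psi)$.* Let $\kappa:\Sigma\to\mathbb R/\mathbb Z$ be smooth and everywhere within $\eta$ of $\bar\phi$. Let $c\in[1/3,2/3]$ be a regular value. We claim that the essential components of $\kappa^{-1}(c)$ define a member of $\mathcal C(\psi)$.

A lift of a component of $\kappa^{-1}(c)$ is mapped by $\phi$ into an open edge. So that component lies in $\ker\psi$.

Let $R$ be a component of $\Sigma\setminus\kappa^{-1}(c)$, and let $\widetilde R$ be a component of its preimage. No path in $\widetilde R$ has an image that crosses a whole edge, since $\kappa$ would take the value $c$ along it. Thus $\phi(\widetilde R)$ either contains exactly one vertex or lies in an open edge. In both cases $\psi(\pi_1R)$ is conjugate into $H$. Up to isotopy, each piece of the multicurve is such a region $R$ with some discs added. This proves the claim, and shows that $\mathcal C(\psi)$ is nonempty.

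*Adapted maps.* Say that $\phi$ is *adapted* to $\sigma\in\mathcal C(\psi)$ if, for some representative of $\sigma$, it is constant on each lift of each curve. Adapted maps exist, because the curves lie in $\ker\psi$ and $T$ is contractible. Any two are joined by a path of adapted maps: first match the representatives by an ambient isotopy, then use the geodesic homotopy. A map adapted to $\sigma$ is adapted to every smaller multicurve.

*Contracting a loop.* Let $(\sigma_j)$ be a cyclic sequence in $\mathcal C(\psi)$ whose consecutive terms are comparable. Divide the boundary of a disc $D$ into corresponding closed arcs $I_j$. At $I_j\cap I_{j+1}$ choose a map adapted to $\sigma_j\cup\sigma_{j+1}$. Join these maps to obtain a continuous family $\phi_z$, $z\in\partial D$, such that $\phi_z$ is adapted to $\sigma_j$ for $z\in I_j$.

Extend the family over $D$ by geodesic coning. Choose a smooth family $\kappa_z$ everywhere within $\eta$ of $\bar\phi_z$.

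For each $z\in D$ choose a regular value $c_z\in[1/3,2/3]$ of $\kappa_z$, and let $\tau_z\in\mathcal C(\psi)$ be the resulting multicurve. If $z\in I_j$, we also require $c_z$ to be more than $\eta$ from the constant values of $\bar\phi_z$ on the curves of $\sigma_j$. There are at most $30$ such values in all, so this is possible. Then $\tau_z\cup\sigma_j$ is a multicurve.

Choose a connected open neighbourhood $U_z$ of $z$ on which $c_z$ remains a regular value, and which meets $I_j$ only if $z\in I_j$. Throughout $U_z$, the level set at $c_z$ represents $\tau_z$. If $U_z$ meets $U_{z'}$, then $\tau_z\cup\tau_{z'}$ is a multicurve, since both come from level sets of one function.

Take a finite subcover. Triangulate $D$ so that the $I_j$ are subcomplexes and every simplex lies in a member of the subcover. For a simplex $\Delta$ put
$$\Lambda(\Delta)=\bigcup_{\Delta\subset U_z}\tau_z\ \cup\bigcup_{\Delta\subset I_j}\sigma_j ,$$
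where $U_z$ runs over the subcover. The terms are pairwise compatible, so $\Lambda(\Delta)\in\mathcal C(\psi)$. The map $\Lambda$ reverses inclusion, and therefore defines a map $D\to\mathcal C(\psi)$.

On the boundary, $\Lambda(\Delta)$ contains $\Lambda_0(\Delta)=\bigcup_{\Delta\subset I_j}\sigma_j$, and $\Lambda_0$ represents the given loop. Comparable poset maps are homotopic. So the loop is null-homotopic.

The same argument, with $D$ an interval and $I_1,I_2$ its endpoints, proves connectedness. ∎

## 6. Contracting loops over $G$

**Proposition 6.1.** *Let $n$ be sufficiently large. For every homomorphism $f:\pi\to G$, every edge loop in $\mathcal C(f)$ whose vertices are null for $f$ is null-homotopic in $\mathcal C(f)$.*

*Proof.* We first make choices that depend only on $\Sigma$.

Let $A=\operatorname{Aut}^+(\pi)$, the mapping class group of $\Sigma$ with a base point. It is finitely presented. It acts on multicurves with finitely many orbits and with finitely generated stabilizers [HT, FM].

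Choose a finite set $\mathcal T$ of multicurves that meets every orbit and is closed under taking subsets. Choose a finite symmetric generating set $S$ of $A$ that contains

* generators for the stabilizer of each member of $\mathcal T$, and
* an element taking $\tau$ to $\tau'$ whenever $\tau,\tau'\in\mathcal T$ lie in the same orbit.

There is an $\ell\ge2$ such that the Cayley graph of $(A,S)$ becomes a simply connected complex $\mathcal K$ on attaching 2-cells along loops of length at most $\ell$.

Fix standard generators of $\pi$. Let $E\subset\pi$ be a word-metric ball about $1$, of radius at least the length of the surface relator. Take it large enough to contain

* the image of each standard generator under each element of $S$, and
* generators for a conjugate of $\pi_1P$, for each piece $P$ of each member of $\mathcal T$.

We prove the proposition for $n>21\,\ell\,|E|^2$.

*Local lifts of $f$.* For $a\in A$ let
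$$J(a)=[n]\setminus\bigcup_{e,e'\in E}B\bigl(f(a(e)),f(a(e'))\bigr).$$
If $J\subset J(a)$, the map $s_J\circ f\circ a$ is multiplicative on pairs of elements of $E$. Its values on the standard generators therefore satisfy the surface relation, and the homomorphism they define agrees with it on $E$. So there is a unique homomorphism
$$f_{a,J}:\pi\to Q_J$$
that agrees with $s_J\circ f$ on $a(E)$. These homomorphisms are compatible with the projections, and they lift $f$.

If $b\in S$ and $J\subset J(a)\cap J(ab)$, then $f_{a,J}=f_{ab,J}$. Indeed, the images of the standard generators under $ab$ lie in both $a(E)$ and $ab(E)$.

For a closed cell $\Delta$ of $\mathcal K$, let $J(\Delta)$ be the intersection of the sets $J(a)$ over its vertices. It is nonempty by the choice of $n$. By the previous paragraph, $f_{a,J(\Delta)}$ is the same for all vertices $a$ of $\Delta$. Put
$$\mathcal C_\Delta=\mathcal C(f_{a,J(\Delta)})\subset\mathcal C(f).$$
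If $\Delta'$ is a face of $\Delta$, then $\mathcal C_{\Delta'}\subset\mathcal C_\Delta$. Each $\mathcal C_\Delta$ is nonempty, connected and simply connected by Lemma 5.1. Induction over skeleta gives a map
$$\Psi:\mathcal K\to\mathcal C(f)\quad\text{with}\quad\Psi(\Delta)\subset\mathcal C_\Delta .$$

*Lifting the loop to $\mathcal K$.* For a multicurve $\sigma$, let $A(\sigma)=\{a\in A:a^{-1}\sigma\in\mathcal T\}$. This set is nonempty and has the following properties.

(a) If $\sigma\subset\sigma'$, then $A(\sigma')\subset A(\sigma)$.

(b) $A(\sigma)$ spans a connected subgraph of the Cayley graph. To see this, let $a^{-1}\sigma=\tau$ and $a'^{-1}\sigma=\tau'$ lie in $\mathcal T$. Choose $b\in S$ with $b\tau'=\tau$. Then $(ab)^{-1}\sigma=\tau'$, and $(ab)^{-1}a'$ is a product of elements of $S$ that stabilize $\tau'$.

(c) If $\sigma$ is null for $f$ and $a\in A(\sigma)$, then $\sigma\in\mathcal C_a$. Indeed, up to conjugacy the group of each piece is generated by elements of $a(E)\cap\ker f$. These are killed by $f_{a,J(a)}$, because $s_{J(a)}(1)=1$.

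Let $(\sigma_j)$ be the given loop. Choose $a_j\in A(\sigma_j\cup\sigma_{j+1})$. By (a) and (b), we can join $a_{j-1}$ to $a_j$ by an edge path $\lambda_j$ with vertices in $A(\sigma_j)$. These paths form a loop $\lambda$ in $\mathcal K$.

For each vertex $a$ of $\lambda_j$, use (c) to choose a path in $\mathcal C_a$ from $\Psi(a)$ to $\sigma_j$. For an edge $e$ of $\lambda_j$, the path $\Psi(e)$ and the two chosen paths form a loop in $\mathcal C_e$, which contracts there. At $a_j$, the two chosen paths and the edge from $\sigma_j$ to $\sigma_{j+1}$ form a loop in $\mathcal C_{a_j}$, which also contracts.

Thus the given loop is freely homotopic to $\Psi(\lambda)$. It is null-homotopic because $\mathcal K$ is simply connected. ∎

## 7. Removing the nonabelian pieces

Let $f:\pi\to G$ be onto on $H_1(-;\mathbb Q)$, and let $\sigma\in\mathcal C(f)$. Write $\beta(\sigma)$ for the first Betti number of the dual graph of $\sigma$.

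Since $H$ maps to zero in $H_1(G)=\mathbb Z^4$, the map $H_1(\Sigma)\to H_1(G)$ factors through the homology of the dual graph. Hence $\beta(\sigma)\ge4$, and
$$\sum_{P}\operatorname{genus}(P)=6-\beta(\sigma)\le2, \tag{7.1}$$
where $P$ runs over the pieces of $\sigma$.

For a piece $P$, let $\widehat P$ be the closed surface obtained by capping its boundary with discs. The group $I(P)=f(\pi_1P)$ is a quotient of $\pi_1\widehat P$.

Let $N(\sigma)\subset\ker f$ be the normal closure in $\pi$ of all the subgroups $\ker(f|_{\pi_1P})$. It contains the curves of $\sigma$. By van Kampen's theorem,
$$\pi/N(\sigma)\text{ is the free product of the groups }I(P)\text{ and }\beta(\sigma)\text{ copies of }\mathbb Z. \tag{7.2}$$
If $\sigma\subset\tau$, then $N(\tau)\subset N(\sigma)$.

Call $\sigma$ *tame* if every $I(P)$ is abelian, and *wild* otherwise. A member of $\mathcal C(f)$ that contains a tame multicurve is tame. Null multicurves are tame.

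**Lemma 7.1.** *Suppose $\sigma\subset\tau\subset\tau'$ in $\mathcal C(f)$, with $\sigma$ wild and $\tau$ tame. Then $N(\tau)=N(\tau')$.*

*Proof.* Let $P$ be a piece of $\sigma$ with $I(P)$ nonabelian. Its genus is at least two. By (7.1), its genus is exactly two and all other pieces of $\sigma$ are planar.

The curves of $\tau\setminus\sigma$ cut $P$ into pieces $R_i$. If their dual graph has first Betti number $\beta$, then
$$\beta+\sum_i\operatorname{genus}(R_i)=2 .$$
The group $I(P)$ is a quotient of the free product of $\beta$ copies of $\mathbb Z$ and the abelian groups $I(R_i)$. At least two of these factors must be nontrivial, and planar pieces give trivial factors. It follows that every piece $R$ of $\tau$ is either planar, or has genus one and $I(R)\ne1$.

By induction we may assume that $\tau'=\tau\cup\{c\}$, with $c$ in a piece $R$ of $\tau$. We must show that $\ker(f|_{\pi_1R})\subset N(\tau')$.

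If $c$ bounds a disc in $\widehat R$, it splits $R$ into a planar piece and a piece $R'$ with $\pi_1\widehat{R'}=\pi_1\widehat R$. The kernel is then normally generated by $c$, the curves of $\partial R$, and $\ker(f|_{\pi_1R'})$.

Otherwise $\widehat R$ is a torus, and $\pi_1\widehat R/\langle c\rangle\cong\mathbb Z$ maps onto $I(R)$. The group $I(R)$ is nontrivial and torsion-free, so this map is an isomorphism. The kernel is then normally generated by $c$ and the curves of $\partial R$.

In both cases the kernel lies in $N(\tau')$. ∎

Let $\mathcal P$ be the set of subgroups $N(\tau)$ with $\tau$ tame, ordered by inclusion.

**Corollary 7.2.** *If an edge loop of tame multicurves is null-homotopic in $\mathcal C(f)$, then its image under $N$ is null-homotopic in $\mathcal P$.*

*Proof.* Form a complex $\mathcal P^+$ from $\mathcal P$ by adding a vertex $\infty$ and an edge from $\infty$ to every vertex, but no higher simplices. Send each wild multicurve to $\infty$ and each tame multicurve $\tau$ to $N(\tau)$.

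A chain of tame multicurves goes to a simplex of $\mathcal P$. In any other chain the smallest member is wild, so Lemma 7.1 shows that all its tame members have the same image. We therefore have a simplicial map $\mathcal C(f)\to\mathcal P^+$, and the image loop contracts in $\mathcal P^+$.

By van Kampen's theorem, the fundamental group of each component of $\mathcal P$ injects into $\pi_1\mathcal P^+$. ∎

## 8. Proof of Theorem 3.1

Take $n$ as in Proposition 6.1. By (T2), we may assume that the trisection $Y=Y_1\cup Y_2\cup Y_3$ has genus exactly $6$, with central surface $\Sigma$. Let $f:\pi\to G$ be induced by $\varphi|_\Sigma$. It is onto on rational first homology by (T1), so Section 7 applies.

Name the three handlebodies so that $\partial Y_i=V_i\cup V_{i+1}$, with indices modulo $3$. Put
$$K_i=\ker(\pi\to\pi_1V_i),\qquad K_i'=\ker(\pi\to\pi_1Y_i).$$

### Step 1: the trisection gives a contractible hexagon in $\mathcal P$

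Suppose a multicurve consists of meridians of $V_i$ and contains a cut system for $V_i$. Its pieces are planar, so it is null for $f$, and its subgroup $N$ is $K_i$.

Any two cut systems for $V_i$ are related by handle slides, and the systems before and after a slide can be made disjoint. So any two are joined by an edge path of multicurves of this kind.

By (T3), $V_i$ and $V_{i+1}$ have cut systems in standard position. They share a multicurve $\mu_i$ of $k_i$ curves, and the remaining curves form dual pairs. The multicurve $\mu_i$ has a single piece, whose fundamental group normally generates $K_i'$. Thus $\mu_i$ is null for $f$, and $N(\mu_i)=K_i'$.

Joining these paths gives a loop of null multicurves. Apart from repeated vertices, its image under $N$ is the hexagon
$$K_1\subset K_1'\supset K_2\subset K_2'\supset K_3\subset K_3'\supset K_1. \tag{8.1}$$
By Proposition 6.1 and Corollary 7.2, this hexagon is null-homotopic in $\mathcal P$, and hence in the 2-skeleton $\mathcal P^{(2)}$.

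### Step 2: factoring the map $\varphi$

Use functorial classifying spaces, and write $L_N=\pi/N$ for $N\in\mathcal P$. Let $U$ be the part of $\operatorname{hocolim}_{N\in\mathcal P}BL_N$ that lies over $\mathcal P^{(2)}$. Explicitly, $U$ is glued from the spaces
$$BL_{N_0}\times\Delta^p,\qquad N_0\subsetneq\dots\subsetneq N_p,\quad p\le2 .$$
The homomorphisms $\pi\to L_N\to G$ give maps
$$B\pi\times\mathcal P^{(2)}\longrightarrow U\longrightarrow BG .$$

The seven spaces $\Sigma,V_i,Y_i$ are aspherical and share a base point. So $Y$ is homotopy equivalent to the homotopy colimit of the classifying spaces of their fundamental groups. The indexing poset is the cone on a hexagon, with $\Sigma$ as the cone point. Thus
$$Y\simeq(B\pi\times D^2)\cup W,$$
where $W$ is the homotopy colimit of the six spaces $BL_N$ around (8.1). The gluing map $B\pi\times\partial D^2\to W$ is induced by the quotient homomorphisms.

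There is a natural map $W\to U$. A null-homotopy $D^2\to\mathcal P^{(2)}$ from Step 1 extends it over $B\pi\times D^2$. We obtain a map $Y\to U$.

The composite $Y\to U\to BG$ induces $f$ on $\pi$. Since $\pi\to\pi_1Y$ is onto, this composite is homotopic to $\varphi$. It remains to prove that $H_4(U)\to H_4(BG)$ is zero.

### Step 3: coning off tori

By (7.2), each $L_N$ is a finite free product of copies of $\mathbb Z$ and $\mathbb Z^2$. Each $\mathbb Z^2$ factor maps injectively into a conjugate of $H$ in $G$.

Let $\Omega_N$ be the set of commensurability classes of subgroups of $L_N$ isomorphic to $\mathbb Z^2$, with $L_N$ acting by conjugation. By the Kurosh theorem, every such subgroup is conjugate into a $\mathbb Z^2$ factor. Since free factors are malnormal, $\Omega_N$ has one orbit for each $\mathbb Z^2$ factor, with that factor as a stabilizer.

Let $\Omega_G$ be the $G$-set of commensurability classes of $\mathbb Z^2$ subgroups of conjugates of $H$. Its stabilizers are also isomorphic to $\mathbb Z^2$. To see this, let $Z\cong\mathbb Z^2$ lie in $H$. The edge groups of the amalgam $G$ are cyclic, so every finite-index subgroup of $Z$ fixes exactly one vertex of the Bass–Serre tree. The commensurator of $Z$ therefore lies in $H$. The projection of $Z$ to $\Gamma$ is infinite cyclic and has infinite cyclic commensurator $Z'$. So the commensurator of $Z$ is $Z'\times\langle t\rangle\cong\mathbb Z^2$.

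For $N\subset N'$, the maps $L_N\to L_{N'}\to G$ are injective on all $\mathbb Z^2$ subgroups. They therefore induce compatible equivariant maps $\Omega_N\to\Omega_{N'}\to\Omega_G$.

For a group $L$ and an $L$-set $\Omega$, let $\widehat B(L,\Omega)$ be the double mapping cylinder of
$$BL\longleftarrow EL\times_L\Omega\longrightarrow\Omega/L .$$
This construction is functorial. It attaches to $BL$ one cone for each orbit, over the classifying space of the stabilizer. In our situation it has two consequences.

* The space $\widehat B(L_N,\Omega_N)$ is homotopy equivalent to a wedge of circles and tori with all the tori coned off. So it has the homotopy type of a graph.
* Up to homotopy, $\widehat B(G,\Omega_G)$ is obtained from $BG$ by attaching cones on 2-tori. So $H_4(BG)\to H_4(\widehat B(G,\Omega_G))$ is injective.

Define $\widehat U$ as we defined $U$, with $\widehat B(L_N,\Omega_N)$ in place of $BL_N$. We have a commutative square
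$$\begin{array}{ccc}U&\longrightarrow&BG\\ \downarrow&&\downarrow\\ \widehat U&\longrightarrow&\widehat B(G,\Omega_G).\end{array}$$

Filter $\widehat U$ by the skeleta of $\mathcal P^{(2)}$. In the resulting spectral sequence, $E^1_{p,q}$ is a sum of groups $H_q(\widehat B(L_N,\Omega_N))$ indexed by the $p$-simplices. It vanishes unless $p\le2$ and $q\le1$. Hence $H_4(\widehat U)=0$.

The right vertical map is injective on $H_4$, so $H_4(U)\to H_4(BG)$ is zero. By Step 2, $\varphi_*[Y]=0$. This proves Theorem 3.1, and with it Theorem A and Corollary C. ∎
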